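\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\VN}{\operatorname{VN}}
\newcommand{\nd}{\mathsf n}
\newcommand{\td}{\mathsf t}
\newcommand{\SLt}{\widetilde{SL}(2,\R)}

\title[Sharp Hausdorff--Young inequalities]{Sharp global and local Hausdorff--Young inequalities beyond solvable and semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Hausdorff--Young constant of a second countable locally compact group is the Babenko--Beckner constant raised to the noncompact dimension, unless the identity component has a semisimple quotient of tube type with infinite center. This covers all amenable groups and all linear Lie groups. For the remaining groups we determine the constant up to a factor $1.014$ for each unit of rank of that center. We also prove that the local Hausdorff--Young constant of every Lie group is the Euclidean one.
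\end{abstract}

\maketitle

\section{Introduction}

The norm of the Fourier transform from $L^p(\R^d)$ to its dual $L^q(\R^d)$ was found in 1961 by Babenko \cite{Bab} for even $q$, and in 1975 by Beckner \cite{Bec} for all $q\geq2$. On nonabelian groups, the inequality with constant one is due to Kunze \cite{Kun} and Terp \cite{Ter}. Klein and Russo \cite{KR} computed the best constant of the Heisenberg groups for even $q$, and Baklouti and Inoue \cite{BI} computed it for compact extensions of $\R^d$. In 2026, Qiu and Xiong \cite{QX} introduced a Hessian inequality and a Gaussian flow which settle the Heisenberg and affine groups for all exponents. Wu and Yang \cite{WY} then treated simply connected completely solvable groups and connected semisimple groups with finite center.

Let $G$ be a second countable locally compact group with a left Haar measure and group von Neumann algebra $\VN(G)$. For $1\leq p\leq2$ put $q=p'=p/(p-1)$ and
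\[
 \F L^q(G)=[\VN(G),L^2(G)]_{2/q},\qquad
 H_p(G)=\sup_{0\neq f\in C_c(G)}\frac{\|f\|_{\F L^q(G)}}{\|f\|_p}.
\]
Thus $H_p(G)\leq1$, and $H_p(\R^d)=B_p^d$, where $B_p=p^{1/(2p)}q^{-1/(2q)}$ and $B_1=1$.

Two integers enter our result. By the Gleason--Yamabe theorem, $G$ has an open subgroup $U$ with a compact normal subgroup $C$ such that $L=U/C$ is a connected Lie group. The \emph{noncompact dimension} $\nd(G)$ of Jing, Tran and Zhang \cite{JTZ} is the codimension of a maximal compact subgroup of $L$. The simple Lie algebras of \emph{tube type} are
\[
 \mathfrak{su}(r,r),\quad \mathfrak{sp}(r,\R)\ (r\geq1),\qquad
 \mathfrak{so}^*(4r)\ (r\geq2),\qquad \mathfrak{so}(2,r)\ (r\geq3),\qquad \mathfrak e_{7(-25)}.
\]
Let $L^\flat$ be the smallest connected normal subgroup of $L$ for which the Lie algebra of $L/L^\flat$ is a sum of such algebras. We write $\td(G)$ for the rank of the center of $L/L^\flat$. Neither integer depends on $U$ or $C$.

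If $\frac1q=\frac{1-\theta}{2k}+\frac{\theta}{2k+2}$ with an integer $k\geq1$ and $0\leq\theta\leq1$, define
\[
 \kappa_p=\Bigl(B_{(2k)'}^{1-\theta}B_{(2k+2)'}^{\theta}\big/B_p\Bigr)^3,
\]
and put $\kappa_1=1$. Then $\kappa_p=1$ for even $q$, and always $1\leq\kappa_p<1.014$; see Remark~\ref{rem:kappa}.

\begin{theorem}\label{thm:global}
For every second countable locally compact group $G$ and every $1\leq p\leq2$,
\[
 B_p^{\nd(G)}\leq H_p(G)\leq\kappa_p^{\td(G)}B_p^{\nd(G)}.
\]
In particular, $H_p(G)=B_p^{\nd(G)}$ for all $p$ if $\td(G)=0$.
\end{theorem}

No connectedness, unimodularity or type I hypothesis is made. Both main theorems of \cite{WY} are contained in the following consequence, where $G_0$ is the identity component.

\begin{corollary}\label{cor:classes}
The equality $H_p(G)=B_p^{\nd(G)}$ holds for all $1\leq p\leq2$ in each of these cases:
\begin{enumerate}[\rm(i)]
\item $G_0$ is amenable, for example solvable;
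\item $G$ is a Lie group and $G_0$ modulo its radical has finite center, for example $G$ is linear or complex;
\item $G$ is a Lie group whose Lie algebra has no simple quotient of tube type, for example the universal cover of $SU(r,s)$ with $r\neq s$.
\end{enumerate}
\end{corollary}

Our second result has no exceptional case. For a neighborhood $W$ of the identity, let $H_p(G;W)$ be the supremum defining $H_p(G)$, restricted to functions supported in $W$. Put $H_p^{\rm loc}(G)=\inf_WH_p(G;W)$. Cowling, Martini, M\"uller and Parcet \cite{CMMP} proved that $H_p^{\rm loc}(G)\geq B_p^{\dim G}$ for Lie groups. They obtained the matching upper bound for central functions on compact groups. For even $q$, equality follows from the nonlinear Brascamp--Lieb theorem of Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF}. To our knowledge, equality for other exponents was open even for $SU(2)$.

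\begin{theorem}\label{thm:local}
For every Lie group $G$ and every $1\leq p\leq2$,
\[
 H_p^{\rm loc}(G)=B_p^{\dim G}.
\]
More precisely, if $W_\delta=\exp\{X:|X|\leq\delta\}$, then $H_p(G;W_\delta)=B_p^{\dim G}+O(\delta^{1/4})$ as $\delta\to0$.
\end{theorem}

We expect that $H_p(G)=B_p^{\nd(G)}$ always holds. We do not prove this when $\td(G)>0$ and $q$ is not even. The first such group is the universal cover $\SLt$, for which we obtain $B_p^3\leq H_p\leq\kappa_pB_p^3$.

The analogous problem for Young's inequality has been solved. Satomi \cite{Sat} proved the upper bound for connected groups as in Corollary~\ref{cor:classes}(ii), and Wu and Yang \cite{WY2} found the constant of every second countable locally compact group. By the argument of \cite{KR}, their theorem gives the upper bound in Theorem~\ref{thm:global} for even $q$. We use it only for $\SLt$, and only when $\td(G)>0$.

Several of our tools come from earlier work. The flow is that of \cite{QX}, and its combination with a Kato--Seiler--Simon estimate and with closed subgroups is from \cite{WY}. The reduction to $\SLt$ parallels the work on the Brunn--Minkowski inequality in \cite{JTZ,JT}. Our comparison with Schatten norms is a form of the Fourier--Schur transference of \cite{NR,CS,PRS}. The proof of Theorem~\ref{thm:local} is an induction on scales in the spirit of \cite{BBBCF}. What makes it work for all $q$ is a localization inequality that needs no characters (Corollary~\ref{cor:average}), together with an approximate invariance of the Fourier norm under modulations (Lemma~\ref{lem:transfer}).

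Section~\ref{sec:prelim} contains background. Section~\ref{sec:ext} treats extensions of an arbitrary group by $\R$. Section~\ref{sec:lower} proves the transference estimates and the lower bounds. Theorems~\ref{thm:global} and~\ref{thm:local} are proved in Sections~\ref{sec:global} and~\ref{sec:local}, and Section~\ref{sec:examples} lists examples.

\section{Preliminaries}\label{sec:prelim}

All groups are second countable and locally compact. For $p=1$ and $p=2$, the global and local constants equal one, by approximate identities and Plancherel's theorem. We therefore assume $1<p<2$ unless stated otherwise, and abbreviate $\|f\|_{\F L^q(G)}$ to $\|f\|_{\F(G)}$.

\subsection{The two invariants}

Let $L$ be a connected Lie group with Lie algebra $\mathfrak l$. The Lie algebra $\mathfrak l^\flat$ of $L^\flat$ is the sum of the radical and of the simple Levi factors that are not of tube type. The subgroup $L^\flat$ is closed, being the identity component of the kernel of the action of $L$ on $\mathfrak l/\mathfrak l^\flat$. The same applies to any ideal with semisimple quotient.

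If $M\subseteq L$ is closed, connected and normal, then by \cite[Proposition~2.12]{JTZ}
\begin{equation}\label{eq:additive}
 \nd(L)=\nd(M)+\nd(L/M).
\end{equation}

\begin{lemma}\label{lem:t}
In this situation $\td(L)\leq\td(M)+\td(L/M)$. Equality holds if $L/M\simeq\R$, or if $L/M$ is simple of tube type.
\end{lemma}

\begin{proof}
For a connected semisimple group $T$ with Cartan decomposition $\mathfrak k\oplus\mathfrak p$, the center has rank $z(T)=\nd(T)-\dim\mathfrak p$. Take $T=L/L^\flat$, and let $T_1$ be the image of $M$. By \eqref{eq:additive},
\[
 \td(L)=z(T_1)+z(T/T_1)=z(T_1)+\td(L/M).
\]
The Lie algebra of $M^\flat$ is $\mathfrak m\cap\mathfrak l^\flat$. Hence $M/M^\flat$ covers $T_1$, and $z(T_1)\leq\td(M)$, with equality if $M\cap L^\flat$ is connected. If $L/M$ is simple of tube type, then $M\cap L^\flat=L^\flat$. If $L/M\simeq\R$, then $L^\flat$ maps onto $\R$ because $T$ is perfect. Its kernel $M\cap L^\flat$ is connected because $\R$ is simply connected.
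\end{proof}

Dividing $L$ by a compact normal subgroup does not change $\nd$. It does not change $\td$ either, since such a subgroup has finite image in $L/L^\flat$. For a general group $G$ we have $U/C\simeq G_0/(G_0\cap C)$. Any two choices of $U/C$ thus have a common quotient by compact normal subgroups, so $\nd(G)$ and $\td(G)$ are well defined.

\subsection{Simple groups with infinite center}\label{sub:hermitian}

Let $Q=KAN$ be a connected simple Lie group, with Cartan involution $\vartheta$ and restricted root spaces $\mathfrak q_\alpha$. If its center is finite, then $K$ is maximal compact. Otherwise $Q$ is Hermitian, $K$ is the product of a compact group and $\R$, and $\nd(Q)=\dim AN+1$; see \cite{Kna}.

In the Hermitian case we use the following facts from \cite{Moo,KW}. The restricted root system is $C_r$ for tube type and $BC_r$ otherwise. The longest positive roots $\alpha_1,\dots,\alpha_r$ have multiplicity one. A generator $Z$ of the center of $\mathfrak k$ has a Killing-orthogonal decomposition
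\begin{equation}\label{eq:Z}
 Z=Z'+\sum_{j=1}^r(E_j+\vartheta E_j),\qquad 0\neq E_j\in\mathfrak q_{\alpha_j},\qquad Z'\in\mathfrak k,\quad [Z',\mathfrak a]=0.
\end{equation}
Finally, $Z'=0$ exactly for tube type.

\subsection{Fourier--Lebesgue spaces}

Let $\lambda$ be the left regular representation and $\Delta$ the modular function. Then $\lambda(f)$ has integral kernel $f(xy^{-1})\Delta(y)^{-1}$. In the couple $(\VN(G),L^2(G))$, an operator $T$ is identified with $f\in L^2(G)$ if $T\xi=f*\xi$ for all $\xi\in C_c(G)$. Interpolation gives
\begin{equation}\label{eq:HY}
 \|f\|_{\F(G)}\leq\|f\|_p.
\end{equation}
It also shows that left translations and multiplications by unitary characters are isometries of $\F L^q(G)$. The constant $H_p(G)$ does not depend on the normalization of Haar measure.

The space $\F L^q(G)$ is isometric to the noncommutative space $L^q(\VN(G))$, with $f$ corresponding to $\lambda(f)\Delta^{1/q}$, and $C_c(G)$ is dense in it \cite{Ter,Izu,Cas}. Since $\VN(G\times\R^d)=\VN(G)\mathbin{\overline\otimes}L^\infty(\R^d)$, the partial Fourier transform $\widehat F(g,\xi)=\int F(g,s)e^{-2\pi is\cdot\xi}\,ds$ satisfies
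\begin{equation}\label{eq:product}
 \|F\|_{\F(G\times\R^d)}^q=\int_{\R^d}\|\widehat F(\cdot,\xi)\|_{\F(G)}^q\,d\xi.
\end{equation}

Let $M\subseteq G$ be a closed subgroup and $\iota:\VN(M)\to\VN(G)$ the inclusion. Choose a Borel section $\sigma:M\backslash G\to G$. In the coordinates $g=m\sigma(x)$, Haar measure has the form $dm\,d\nu(x)$. Put $f_x(m)=f(m\sigma(x))$.

\begin{lemma}[{\cite[Lemma~5.1]{WY}}]\label{lem:assembly}
The contraction
\[
 L^1(\nu;\VN(M))\to\VN(G),\qquad u\mapsto\int\iota(u(x))\lambda(\sigma(x))\,d\nu(x),
\]
is compatible with the unitary $(f_x)_x\mapsto f$ from $L^2(\nu;L^2(M))$ to $L^2(G)$. They interpolate to a contraction
\[
 \mathcal A:L^p(\nu;\F L^q(M))\to\F L^q(G)
\]
that sends $(f_x)_x$ to $f$ for $f\in L^p(G)$.
\end{lemma}

Applying the Hausdorff--Young inequality of $M$ to each $f_x$, we get
\begin{equation}\label{eq:subgroup}
 H_p(G)\leq H_p(M).
\end{equation}

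The next inequality is due to Qiu and Xiong \cite[Section~3]{QX} for semifinite algebras, and was extended to all von Neumann algebras in \cite[Lemma~3.9]{WY}. The differentiability is from \cite{PSTZ}.

\begin{lemma}\label{lem:hessian}
On a noncommutative $L^q$-space, the function $\psi(Y)=\|Y\|^p$ is twice continuously real Fr\'echet differentiable away from zero, and
\[
 D^2\psi(Y)[X,X]\geq(p-1)D^2\psi(Y)[iX,iX].
\]
\end{lemma}

We also use Stafney's lemma \cite[Lemma~2.5]{Sta}. For $x\in X_0\cap X_1$, the norm of $x$ in $[X_0,X_1]_\theta$ can be computed with \emph{elementary} families $\sum_{j=1}^m\phi_j(z)x_j$ that equal $x$ at $\theta$. Here $x_j\in X_0\cap X_1$, and the scalar functions $\phi_j$ are continuous on the closed strip, holomorphic inside, and vanish at infinity. If $x$ lies in a dense subspace of $X_0\cap X_1$, the $x_j$ may be taken in that subspace. To see this, perturb them and correct the value at $\theta$ by $e^{(z-\theta)^2}$ times a small vector.

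\section{One-dimensional extensions of arbitrary groups}\label{sec:ext}

Let $G=N\rtimes\R$. Write its elements as $ne_t$, where $t\mapsto e_t$ is a one-parameter subgroup. Haar measure is $e^{-\omega t}\,dn\,dt$ for some $\omega\in\R$. Put $f_t(n)=f(ne_t)$.

\begin{theorem}\label{thm:ext}
For every $f\in L^p(G)$,
\[
 \|f\|_{\F(G)}\leq B_p\Bigl(\int_\R\|f_t\|_{\F(N)}^pe^{-\omega t}\,dt\Bigr)^{1/p}.
\]
In particular, $H_p(G)\leq B_pH_p(N)$.
\end{theorem}

The last assertion is proved in \cite[Theorem~3.1]{WY} for simply connected completely solvable $G$ and unimodular $N$. We follow the same plan, but work directly with the interpolation couple, so that nothing is required of $N$.

\subsection{Gaussian localization}

Let $\gamma_\rho(s)=(p\rho/\pi)^{d/(2p)}e^{-\rho|s|^2}$ on $\R^d$. Then $\|\gamma_\rho\|_p=1$ and $\|\widehat\gamma_\rho\|_q=B_p^d$. For any group $G$ and any continuous map $x:G\to\R^d$, define
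\begin{equation}\label{eq:ell}
 \ell_\rho(f)=\Bigl(\int_{\R^d}\|f\,\gamma_\rho(s-x)\|_{\F(G)}^p\,ds\Bigr)^{1/p}.
\end{equation}
This is a seminorm, and $\ell_\rho(f)\leq\|f\|_p$ by \eqref{eq:HY}.

\begin{lemma}\label{lem:flow}
If $x:G\to\R$ is a homomorphism and $f\in C_c(G)$, then $\|f\|_{\F(G)}\leq\ell_\rho(f)$ for all $\rho>0$.
\end{lemma}

\begin{proof}
Assume $f\neq0$. Put $Y=fe^{-ax^2+bx}$ and $V(a,b)=\psi(Y)$. By \eqref{eq:HY}, $Y$ depends smoothly on $(a,b)$ as a nonzero element of $\F L^q(G)$. The function $r\mapsto\psi(e^{irx}Y)$ is constant, so
\[
 D^2\psi(Y)[ixY,ixY]=D\psi(Y)[x^2Y]=-\partial_aV.
\]
Lemma~\ref{lem:hessian} now gives
\[
 \partial_b^2V=D^2\psi(Y)[xY,xY]+D\psi(Y)[x^2Y]\geq-p\,\partial_aV.
\]
The functions $V$, $\partial_aV$ and $\partial_bV$ grow at most exponentially in $b$, locally uniformly in $a$. Let $\zeta$ be a standard normal variable and $v=\sqrt{2a/p}$. Integration by parts gives $\mathbb E[\zeta\,\partial_bV(a,v\zeta)]\geq-pv\,\mathbb E\,\partial_aV(a,v\zeta)$. Therefore
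\[
 \frac{d}{da}\mathbb E\,V(a,v\zeta)
 =\mathbb E\,\partial_aV(a,v\zeta)+\frac1{pv}\mathbb E[\zeta\,\partial_bV(a,v\zeta)]\geq0.
\]
At $a=0$ the expectation equals $\|f\|_{\F(G)}^p$. At $a=\rho$, the substitution $v\zeta=2\rho s$ shows that it equals $\ell_\rho(f)^p$.
\end{proof}

\subsection{Product functions and freezing}

We return to $G=N\rtimes\R$ and write $(h\otimes b)(ne_t)=h(n)b(t)$.

\begin{lemma}\label{lem:kss}
For $h\in C_c(N)$ and $b\in L^p(\R)$,
\[
 \|h\otimes e^{\omega t/p}b\|_{\F(G)}\leq\|h\|_{\F(N)}\|\widehat b\|_q.
\]
\end{lemma}

\begin{proof}
Both sides are continuous in $b\in L^p$, so let $b\in C_c^\infty(\R)$. Put $\theta=2/q$. Choose a nearly optimal elementary family $h_z$ for $h$. Choose likewise a family $\widehat{b_z}$ for $\widehat b$ in $[C_0(\R),L^2(\R)]_\theta=L^q(\R)$, with $b_z\in C_c^\infty(\R)$. Set
\[
 F_z=h_z\otimes e^{\omega t(1-z/2)}b_z.
\]
By Lemma~\ref{lem:assembly}, $F_z$ corresponds to the operator
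\[
 \iota(h_z)\int_\R e^{-\omega tz/2}b_z(t)\lambda(e_t)\,dt.
\]
The $b_z$ have a common compact support, so $F_z$ is an admissible analytic family in $\VN(G)\cap L^2(G)$. For $\operatorname{Re}z=0$, the spectral theorem bounds its operator norm by $\|h_z\|_{\VN(N)}\|\widehat{b_z}\|_\infty$. For $\operatorname{Re}z=1$, we have $\|F_z\|_2=\|h_z\|_2\|\widehat{b_z}\|_2$. Since $F_\theta=h\otimes e^{\omega t/p}b$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
By \eqref{eq:HY} we may assume $f\in C_c(G)$. Apply Lemma~\ref{lem:flow} with $x(ne_t)=t$, and write $f\gamma_\rho(s-x)$ as $f_s\otimes\gamma_\rho(s-\cdot)$ plus a remainder. Estimate the first term by Lemma~\ref{lem:kss} and Beckner's inequality, and the remainder by \eqref{eq:HY}. This yields
\[
 \|f\|_{\F(G)}\leq B_p\Bigl(e^{\omega^2/(4p\rho)}\int\|f_s\|_{\F(N)}^pe^{-\omega s}\,ds\Bigr)^{1/p}
 +\Bigl(\int\gamma_\rho(r)^p\,\Omega(r)\,dr\Bigr)^{1/p},
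\]
where $\Omega(r)=\int\|f_t-f_{t+r}\|_p^pe^{-\omega t}\,dt$. The function $\Omega$ is continuous, vanishes at $0$, and grows at most exponentially. Let $\rho\to\infty$.
\end{proof}

\subsection{Localization without characters}

The mixed norm in Theorem~\ref{thm:ext} gives a substitute for Lemma~\ref{lem:flow} when $x$ is not a homomorphism. Let $\mu_\rho$ be the Gaussian probability measure $B_p^{-dq}|\widehat\gamma_\rho(\xi)|^q\,d\xi$ on $\R^d$.

\begin{corollary}\label{cor:average}
For any group $G$, any continuous $x:G\to\R^d$ and any $f\in L^p(G)$,
\[
 \Bigl(\int_{\R^d}\|e^{-2\pi i\xi\cdot x}f\|_{\F(G)}^q\,d\mu_\rho(\xi)\Bigr)^{1/q}\leq\ell_\rho(f).
\]
\end{corollary}

\begin{proof}
Put $F(g,s)=f(g)\gamma_\rho(s-x(g))$ on $G\times\R^d$. Theorem~\ref{thm:ext}, applied $d$ times, gives $\|F\|_{\F(G\times\R^d)}\leq B_p^d\ell_\rho(f)$. Now use \eqref{eq:product} and $\widehat F(\cdot,\xi)=\widehat\gamma_\rho(\xi)e^{-2\pi i\xi\cdot x}f$.
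\end{proof}

\section{Transference and the lower bounds}\label{sec:lower}

\subsection{Comparison with Schatten norms}

Write $S^q$ for the Schatten class on $L^2(G)$ and $|E|$ for the Haar measure of $E$. Bounded functions are identified with multiplication operators.

\begin{lemma}\label{lem:transfer}
Let $\Sigma,E,F\subseteq G$ be nonempty compact sets with $|E|>0$ and $\Sigma E\subseteq F$. Suppose that $\Lambda^{-1}\leq\Delta\leq\Lambda$ on $E$. Let $f\in L^p(G)$ vanish outside $\Sigma$.
\begin{enumerate}[\rm(i)]
\item Put $T_E(f)=|E|^{-1/q}\|\lambda(f)1_E\|_{S^q}$. Then
\[
 \Lambda^{-1/2}T_E(f)\leq\|f\|_{\F(G)}\leq\bigl(\Lambda|F|/|E|\bigr)^{1/2}T_E(f).
\]
\item If $w:G\to\mathbb T$ is continuous and $|w(gz)-w(g)w(z)|\leq\eta$ for $g\in\Sigma$ and $z\in E$, then
\[
 \|f\|_{\F(G)}\leq\Lambda\bigl(|F|/|E|\bigr)^{1/2}\|wf\|_{\F(G)}+\eta\|f\|_p.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
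By density we may assume $f\in L^2(G)$. The map $T\mapsto T1_E$ is contractive on $\VN(G)$, and the kernel formula gives $\|\lambda(h)1_E\|_{S^2}^2=\|h\|_2^2\int_E\Delta^{-1}$. Interpolation proves the first inequality in (i).

For the converse, let $R_z\xi(y)=\Delta(z)^{1/2}\xi(yz)$ be the right regular representation. For a bounded operator $A$, define the weak integral
\[
 \Psi(A)=\frac1{|E|}\int_GR_z1_FA1_ER_z^*\,dz.
\]
We have $\int R_z1_ER_z^*\,dz=|E|I$, and likewise for $F$. The Cauchy--Schwarz inequality thus gives $\|\Psi(A)\|\leq(|F|/|E|)^{1/2}\|A\|$. Also $\Psi(A)$ commutes with every $R_z$, so it belongs to $\VN(G)$.

Suppose $A\in S^2$, and let $k$ be the kernel of $1_FA1_E$. Conjugation by $R_z$ changes $k(x,y)$ to $\Delta(z)k(xz,yz)$. Hence $\Psi(A)=\lambda(a)$, where
\begin{equation}\label{eq:a}
 a(g)=\frac1{|E|}\int_E\Delta(z)k(gz,z)\,dz.
\end{equation}
By the Cauchy--Schwarz inequality,
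\[
 \|a\|_2^2\leq\frac1{|E|}\int_E\Delta(z)\int_G|k(x,z)|^2\,dx\,dz\leq\frac\Lambda{|E|}\|A\|_{S^2}^2.
\]
Since $\Lambda\geq1$ and $|F|\geq|E|$, interpolation yields
\begin{equation}\label{eq:Psi}
 \|\Psi(A)\|_{\F(G)}\leq\bigl(\Lambda|F|/|E|\bigr)^{1/2}|E|^{-1/q}\|A\|_{S^q}.
\end{equation}

Take $A=\overline w\,\lambda(wf)1_E\,w$, which has the same $S^q$-norm as $\lambda(wf)1_E$. Its kernel is supported in $F\times E$, and \eqref{eq:a} gives $a=mf$ with
\[
 m(g)=\frac1{|E|}\int_E\overline{w(gz)}\,w(g)w(z)\,dz.
\]
For $w=1$, \eqref{eq:Psi} is the second inequality in (i). In general, \eqref{eq:Psi} and the first inequality in (i) give $\|mf\|_{\F(G)}\leq\Lambda(|F|/|E|)^{1/2}\|wf\|_{\F(G)}$. Since $|1-m|\leq\eta$ on $\Sigma$, (ii) follows from \eqref{eq:HY}.
\end{proof}

\subsection{Concentration at a compact subgroup}

Let $U\subseteq G$ be an open subgroup, and let $\pi:U\to L$ be a quotient map with compact kernel onto a Lie group. Let $K\subseteq L$ be a compact subgroup, with Haar probability measure $dk$. Choose an $\operatorname{Ad}(K)$-invariant complement $V$ of $\mathfrak k$ in $\mathfrak l$, with an invariant inner product. Put $d=\dim V$ and $V_R=\{X\in V:|X|\leq R\}$.

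The map $(k,X)\mapsto k\exp X$ gives coordinates near $K$. Normalize Haar measure on $G$ so that its image under $\pi$ is $J(X)\,dk\,dX$ there, with $J(0)=1$. For $\operatorname{Ad}(K)$-invariant $u\in C_c(V)$ and small $\varepsilon>0$, put
\[
 u_\varepsilon(g)=\varepsilon^{-d}u(X/\varepsilon)\quad\text{if }\pi(g)=k\exp X\text{ in these coordinates},
\]
and $u_\varepsilon(g)=0$ otherwise. This function is bi-invariant under $\pi^{-1}(K)$.

\begin{proposition}\label{prop:contract}
As $\varepsilon\to0$,
\[
 \varepsilon^{d/q}\|u_\varepsilon\|_p\to\|u\|_p,\qquad
 \varepsilon^{d/q}\|u_\varepsilon\|_{\F(G)}\to\|\widehat u\|_q.
\]
\end{proposition}

\begin{proof}
The first limit is a change of variables. Let $\operatorname{supp}u\subseteq V_a$, fix $R>0$, and set
\[
 E=\pi^{-1}(K\exp\varepsilon V_R),\qquad F=\pi^{-1}(K\exp\varepsilon V_{R+a+1}).
\]
Uniformly for bounded $X,Y\in V$,
\[
 \exp(\varepsilon X)\exp(\varepsilon Y)\in K\exp\bigl(\varepsilon(X+Y)+O(\varepsilon^2)\bigr),
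\]
with the error term in $V$. Hence $(\operatorname{supp}u_\varepsilon)E\subseteq F$ for small $\varepsilon$. Moreover $|E|\sim\varepsilon^d|V_R|$, $|F|\sim\varepsilon^d|V_{R+a+1}|$, and $\Delta\to1$ uniformly on $E$.

The kernel of $\lambda(u_\varepsilon)1_E$ is left $\pi^{-1}(K)$-invariant in each variable. After rescaling, this operator therefore has the same nonzero singular values as an operator on $L^2(V_{R+a+1})$ with kernel
\[
 (1+O(\varepsilon))\,u(X-Y+O(\varepsilon))\,1_{V_R}(Y).
\]
These operators converge in $S^2$, hence in $S^q$, to $\lambda_V(u)1_{V_R}$. Apply Lemma~\ref{lem:transfer}(i) on $G$ and on the vector group $V$. It shows that $\|\widehat u\|_q$ and all limit points of $\varepsilon^{d/q}\|u_\varepsilon\|_{\F(G)}$ lie between
\[
 T_{V_R}(u)\qquad\text{and}\qquad\Bigl(1+\frac{a+1}R\Bigr)^{d/2}T_{V_R}(u).
\]
Let $R\to\infty$.
\end{proof}

Now let $u$ be radial and approach a Gaussian in $L^p(V)$. Taking $L$ connected and $K$ maximal compact, we obtain
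\begin{equation}\label{eq:lower}
 H_p(G)\geq B_p^{\nd(G)}.
\end{equation}
For a Lie group, taking $L=G$ and $K=\{e\}$ recovers the bound $H_p^{\rm loc}(G)\geq B_p^{\dim G}$ of \cite{CMMP}.

\section{The global theorem}\label{sec:global}

\subsection{Subgroups of full noncompact dimension}

When the center of a simple group is infinite, the Iwasawa subgroup $AN$ misses one noncompact dimension. The next lemma recovers it in a proper subgroup, with a single exception.

\begin{lemma}\label{lem:simple}
Let $Q$ be a connected simple Lie group not isomorphic to $\SLt$. Then $Q$ has a proper closed connected subgroup $P$ with $\nd(P)=\nd(Q)$ and $\td(P)\leq\td(Q)$.
\end{lemma}

\begin{proof}
If the center is finite, take $P=AN$. Otherwise use the notation of Section~\ref{sub:hermitian}, and let $\chi:K\to\R$ be a surjective homomorphism. The kernel of $d\chi$ is $[\mathfrak k,\mathfrak k]$, the orthogonal complement of $Z$ in $\mathfrak k$.

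If $Q$ is not of tube type, put $X=Z'$. Then $\mathfrak s=\R X+\mathfrak a+\mathfrak n$ is a solvable subalgebra.

If $Q$ is of tube type, one of the long roots, say $\alpha=\alpha_r$, is simple. Put $X=E_r+\vartheta E_r$ and
\[
 \mathfrak s=\R X+\mathfrak a+\mathfrak n=\mathfrak q_{-\alpha}+\mathfrak a+\mathfrak n.
\]
We have $[\mathfrak q_{-\alpha},\mathfrak q_\alpha]\subseteq\mathfrak a$ by multiplicity one, and $[\mathfrak q_{-\alpha},\mathfrak q_\beta]\subseteq\mathfrak n$ for all other positive roots $\beta$. So $\mathfrak s$ is a subalgebra. Its quotient by the solvable ideal $\ker\alpha+\sum_{0<\beta\neq\alpha}\mathfrak q_\beta$ is $\mathfrak{sl}(2,\R)$.

In both cases $d\chi(X)\neq0$ by \eqref{eq:Z}, so $\exp(\R X)$ is a closed copy of $\R$ in $K$. Let $P$ be the analytic subgroup with Lie algebra $\mathfrak s$. The group $\exp(\R X)$ acts freely on the connected one-dimensional manifold $P/AN$, hence transitively. Thus $P=\exp(\R X)AN$ is closed and contractible, and
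\[
 \nd(P)=\dim P=\dim AN+1=\nd(Q).
\]
In the first case $\td(P)=0$, and in the second $\td(P)\leq1=\td(Q)$. Finally, $P=Q$ would force $\mathfrak q=\mathfrak{sl}(2,\R)$, and the only group with this Lie algebra and infinite center is $\SLt$.
\end{proof}

\subsection{The exceptional quotient}

We quote the sharp Young inequality on $Q=\SLt$ from \cite[Theorem~1.2]{WY2}. If $1\leq a,b,c\leq2$ and $1/a+1/b=1+1/c$, then
\begin{equation}\label{eq:young}
 \|\phi_1*\phi_2\|_c\leq(B_aB_b/B_c)^3\|\phi_1\|_a\|\phi_2\|_b.
\end{equation}

\begin{proposition}\label{prop:helix}
Let $G$ be unimodular, and let $N$ be a closed normal subgroup with $G/N\simeq\SLt$. Then $H_p(G)\leq\kappa_pB_p^3H_p(N)$.
\end{proposition}

\begin{proof}
The groups $N$ and $Q=G/N$ are unimodular, and conjugation by $G$ preserves the Haar measure of $N$. Hence the maps $(\alpha_yu)(n)=u(y^{-1}ny)$ induce trace-preserving automorphisms of $\VN(N)$. The measure $\nu$ in Lemma~\ref{lem:assembly} is Haar measure on $Q$. It suffices to prove that $\|\mathcal A\|\leq\kappa_pB_p^3$.

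For $f\in C_c(G)$ and $r\geq2$, put
\[
 f^g(n)=f(ng),\qquad f^\sharp(g)=\overline{f(g^{-1})},\qquad m_rf(gN)=\|\lambda_N(f^g)\|_{L^r(\VN(N))}.
\]
The last function is well defined, because changing $g$ in its coset multiplies $\lambda_N(f^g)$ by a unitary. For $f,h\in C_c(G)$ one computes
\[
 (f^\sharp)^g=(\alpha_gf^{g^{-1}})^\sharp,\qquad
 (f*h)^g=\int_Qf^y*\alpha_y(h^{y^{-1}g})\,d(yN).
\]
So $m_r(f^\sharp)(x)=m_rf(x^{-1})$. By the noncommutative H\"older inequality,
\[
 m_r(f*h)\leq m_{r_1}f*m_{r_2}h\qquad\text{if }\frac1r=\frac1{r_1}+\frac1{r_2}\leq\frac12.
\]

Let $q=2k$ with $k\geq1$, and let $h=f*f^\sharp*f*\cdots$ have $k$ factors. Plancherel's theorem and $k-1$ applications of \eqref{eq:young} give
\[
 \|f\|_{\F L^{2k}(G)}^k=\|h\|_2=\|m_2h\|_{L^2(Q)}\leq B_p^{3k}\|m_{2k}f\|_{L^p(Q)}^k.
\]
The fields $(f_x)_x$ with $f\in C_c(G)$ are dense in $L^p(Q;L^p(N))$, hence in $L^p(Q;\F L^q(N))$. Thus $\|\mathcal A\|\leq B_p^3$ for even $q$. Interpolating $\mathcal A$ between $q=2k$ and $q=2k+2$ gives $\|\mathcal A\|\leq\kappa_pB_p^3$ in general.
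\end{proof}

\begin{remark}\label{rem:kappa}
With $s=1/q$, we have $\log B_p=\beta(s)=\frac12\bigl(s\log s-(1-s)\log(1-s)\bigr)$. The function $\beta''(s)=\frac{1-2s}{2s(1-s)}$ is nonnegative and decreasing on $(0,\frac12]$. The error bound for linear interpolation gives
\[
 0\leq\log\kappa_p\leq\frac3{16k(k+1)(2k+1)},\qquad 2k\leq q\leq2k+2.
\]
This is at most $1/160$ for $k\geq2$. For $k=1$, the maximum of $\kappa_p$ occurs where $s(1-s)=27/(16e^2)$, and equals $1.0135\ldots$
\end{remark}

\subsection{Induction on the dimension}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The lower bound is \eqref{eq:lower}. By \eqref{eq:subgroup}, it remains to prove
\[
 H_p(U)\leq\kappa_p^{\td(L)}B_p^{\nd(L)}
\]
whenever $L=U/C$ is a connected Lie group and $C$ is compact. We use induction on $\dim L$, the case $\dim L=0$ being \eqref{eq:HY}. For a closed subgroup $M\subseteq L$, let $U_M$ be its inverse image in $U$.

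\emph{Case 1: $L$ maps onto $\R$.} The kernel $M$ is connected. By \eqref{eq:additive} and Lemma~\ref{lem:t}, $\nd(M)=\nd(L)-1$ and $\td(M)=\td(L)$. The group $U$ is almost connected, hence pro-Lie, so one-parameter subgroups lift from its quotients \cite[Lemma~4.19]{HM}. Therefore $U=U_M\rtimes\R$. Theorem~\ref{thm:ext} gives $H_p(U)\leq B_pH_p(U_M)$, and the induction hypothesis applies to $U_M$.

In the other cases we assume that $L$ does not map onto $\R$. Then $U$ is unimodular, because its modular function factors through $L$.

\emph{Case 2: $L$ is solvable.} The closure $M$ of its commutator subgroup is connected and proper, and $L/M$ is a torus. So $\nd(M)=\nd(L)$ and $\td(M)=0$. Apply \eqref{eq:subgroup} and the induction hypothesis to $U_M$.

\emph{Case 3: $L$ is not solvable.} Choose a simple quotient $Q=L/M$ with $M$ connected, and choose it of tube type if possible. Then
\[
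 \td(L)=\td(M)+\td(Q).
\]
For $Q$ of tube type this is Lemma~\ref{lem:t}. Otherwise all three numbers vanish.

If $Q\simeq\SLt$, then $\nd(M)=\nd(L)-3$ and $\td(M)=\td(L)-1$. Proposition~\ref{prop:helix} and the induction hypothesis for $U_M$ give the claim.

If $Q\not\simeq\SLt$, let $L'$ be the inverse image in $L$ of the subgroup $P$ from Lemma~\ref{lem:simple}. It is closed, connected and proper. We have $\nd(L')=\nd(L)$ and
\[
 \td(L')\leq\td(M)+\td(P)\leq\td(L).
\]
Apply \eqref{eq:subgroup} and the induction hypothesis to $U_{L'}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
In (i), the quotient of $L$ by its radical is compact. Hence $L^\flat=L$, as also holds in (iii). In (ii), $L/L^\flat$ is a quotient of a connected semisimple group with finite center, so its center is finite. Linear and complex groups fall under (ii), because connected semisimple groups that are linear or complex have finite center. In all cases $\td(G)=0$.
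\end{proof}

\begin{remark}
The factor $\kappa_p$ enters only through Proposition~\ref{prop:helix}. Removing it there would prove $H_p(G)=B_p^{\nd(G)}$ for every $G$.
\end{remark}

\section{The local theorem}\label{sec:local}

Let $G$ be a Lie group of dimension $d\geq1$, and identify its Lie algebra with $\R^d$. Fix a small $\delta_0>0$ and a smooth map $x:G\to\R^d$ that inverts $\exp$ near $W_{3\delta_0}$. We use the seminorms $\ell_\rho$ of \eqref{eq:ell} for this map. Constants may depend on $G$, $x$ and $p$.

The first lemma says that Lemma~\ref{lem:flow} nearly holds for functions of small support.

\begin{lemma}\label{lem:step}
There are $r_0,c>0$ with the following property. Let $0<r\leq r_0$ and $s\in\R^d$, and let $h\in L^p(G)$ vanish outside $\{g\in W_{\delta_0}:|x(g)-s|\leq r\}$. Then, for every $\rho>0$,
\[
 \|h\|_{\F(G)}\leq\ell_\rho(h)+c\sqrt r\,(1+r\sqrt\rho)\|h\|_p.
\]
\end{lemma}

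\begin{proof}
Pick $g_0$ in the indicated set. Then $h(g_0\,\cdot)$ vanishes outside $\Sigma=W_{c_1r}$, with $c_1$ independent of $g_0$. For small $r$, Lemma~\ref{lem:transfer} applies with
\[
 E=W_{\sqrt r},\qquad F=W_{\sqrt r+2c_1r},\qquad \Lambda\bigl(|F|/|E|\bigr)^{1/2}=1+O(\sqrt r).
\]
Put $y(g)=x(g_0g)-x(g_0)$. The smooth function $y(gz)-y(g)-y(z)$ vanishes when $g=e$ or $z=e$. It is therefore $O(r^{3/2})$ on $\Sigma\times E$, uniformly in $g_0\in W_{\delta_0}$. Apply Lemma~\ref{lem:transfer}(ii) with $w=e^{-2\pi i\xi\cdot y}$, translate back, and use \eqref{eq:HY}. We obtain
\[
 \|h\|_{\F(G)}\leq\|e^{-2\pi i\xi\cdot x}h\|_{\F(G)}+c_2\sqrt r\,(1+r|\xi|)\|h\|_p,\qquad\xi\in\R^d.
\]
Take the norm in $L^q(\mu_\rho)$. The norm of $|\xi|$ is a constant multiple of $\sqrt\rho$, and Corollary~\ref{cor:average} bounds the first term on the right by $\ell_\rho(h)$.
\end{proof}

\begin{lemma}\label{lem:limit}
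If $f\in C_c(G)$ is supported in the interior of $W_{\delta_0}$, then $\ell_\rho(f)\to B_p^d\|f\|_p$ as $\rho\to\infty$.
\end{lemma}

\begin{proof}
Let $J(X)\,dX$ be Haar measure in exponential coordinates. Put $\phi=|f\circ\exp|^pJ$ on $\{|X|\leq\delta_0\}$, and $\phi=0$ elsewhere. For $h_s=f\gamma_\rho(s-x)$ we have
\[
 \|h_s\|_{\F(G)}^p\leq\|h_s\|_p^p=(\gamma_\rho^p*\phi)(s).
\]
The right side tends to $\phi(s)$, and has an integrable majorant independent of $\rho\geq1$. By dominated convergence, it suffices to show that $\|h_s\|_{\F(G)}/\|h_s\|_p\to B_p^d$ whenever $\phi(s)\neq0$.

Fix such an $s$, and put $\varepsilon=\rho^{-1/2}$. Consider $h_s(\exp s\exp\varepsilon X)$ for $|\varepsilon X|\leq3\delta_0$, extended by zero. After multiplication by a scalar, it converges pointwise to $e^{-|AX|^2}$, where $A$ is the invertible differential at $0$ of $X\mapsto x(\exp s\exp X)$. It is dominated by a fixed Gaussian, so the convergence also holds in $L^p(\R^d)$. Approximate $e^{-|AX|^2}$ in $L^p$ by $u\in C_c(\R^d)$, and control the errors by \eqref{eq:HY}. Proposition~\ref{prop:contract}, with $L=G$ and $K=\{e\}$, shows that the ratio tends to the Euclidean ratio of this Gaussian. That ratio is $B_p^d$.
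\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The lower bound was noted after \eqref{eq:lower}. Let $f\in C_c(G)$ be supported in $W_\delta$, with $\delta<\min(1,\delta_0,r_0)$ and $\|f\|_p=1$. Put $\rho_0=\delta^{-5/2}$. Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:first}
 \|f\|_{\F(G)}\leq\ell_{\rho_0}(f)+2c\,\delta^{1/4}.
\end{equation}

Next let $\rho\geq\rho_0$ and $r=\rho^{-2/5}\leq\delta$. Split $h_s=f\gamma_\rho(s-x)$ as $h_s'+h_s''$, where $h_s'$ is the part on which $|x-s|\leq r$. Apply Lemma~\ref{lem:step} to $h_s'$. Both $\|\cdot\|_{\F(G)}$ and $\ell_\rho$ are bounded by the $L^p$-norm, so
\begin{equation}\label{eq:piece}
 \|h_s\|_{\F(G)}\leq\ell_\rho(h_s)+2\|h_s''\|_p+2c\,\rho^{-1/10}\|h_s\|_p.
\end{equation}
We take the norm of \eqref{eq:piece} in $L^p(ds)$. The left side becomes $\ell_\rho(f)$. The identity
\[
 |s-x|^2+|s'-x|^2=2\Bigl|\frac{s+s'}2-x\Bigr|^2+\frac{|s-s'|^2}2
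\]
gives $\int\ell_\rho(h_s)^p\,ds=\ell_{2\rho}(f)^p$. Also $\int\|h_s\|_p^p\,ds=1$, and by Chebyshev's inequality
\[
 \Bigl(\int\|h_s''\|_p^p\,ds\Bigr)^{1/p}=\|\gamma_\rho1_{\{|s|>r\}}\|_p=O\bigl((r\sqrt\rho)^{-1}\bigr)=O(\rho^{-1/10}).
\]
Hence $\ell_\rho(f)\leq\ell_{2\rho}(f)+c_3\rho^{-1/10}$, with $c_3$ independent of $f$ and $\delta$.

Sum this inequality over $\rho=2^j\rho_0$, $j\geq0$. Since $\rho_0^{-1/10}=\delta^{1/4}$, estimate \eqref{eq:first} and Lemma~\ref{lem:limit} give
\[
 \|f\|_{\F(G)}\leq B_p^d+c_4\,\delta^{1/4}.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:examples}

Every group in Table~\ref{tab} has $\td(G)=0$, so $H_p(G)=B_p^{\nd(G)}$ for all $1\leq p\leq2$. The first row includes groups that are not exponential, such as the universal cover of the motion group of the plane. It also includes groups that are not of type I, such as the Mautner group. The groups in the last three rows are simple with infinite center.

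\begin{table}[ht]
\centering
\begin{tabular}{ll}
\hline
$G$ & $\nd(G)$\\
\hline
any simply connected solvable Lie group & $\dim G$\\
$GL(m,\R)$ and the adelic group $GL(m,\mathbb A_{\mathbb Q})$ & $m(m+1)/2$\\
the affine group $\R^m\rtimes GL(m,\R)$ & $m(m+3)/2$\\
the Poincar\'e group $\R^{m+1}\rtimes SO_0(m,1)$ & $2m+1$\\
the Jacobi group $\mathrm{Heis}_{2m+1}\rtimes Sp(m,\R)$ & $m^2+3m+1$\\
the universal cover of $SU(r,s)$, $r>s\geq1$ & $2rs+1$\\
the universal cover of $SO^*(2m)$, $m\geq3$ odd & $m(m-1)+1$\\
the universal cover of $E_{6(-14)}$ & $33$\\
\hline
\end{tabular}
\caption{Exponents of the sharp constant.}\label{tab}
\end{table}

The global constant depends on the global form of the group, while the local constant does not. For example, $SU(2,1)$ has constant $B_p^4$ and its universal cover has constant $B_p^5$. Both have local constant $B_p^8$. Similarly, $H_p(SU(2))=1$ and $H_p^{\rm loc}(SU(2))=B_p^3$.

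\end{document}
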